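# Klyachko's theorem in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over any field, the Lie module of the symmetric group is induced from a tensor product of Steinberg modules of affine groups. We deduce a formula for Lie powers, and we determine the vertices and sources of all indecomposable summands of the Lie module.

Let $K$ be a field of characteristic $p\ge 0$ and let $\mathrm{Lie}(n)$ be the multilinear part of the free Lie ring on $n$ letters. It is the left ideal of $\mathbb Z\mathfrak S_n$ generated by the Dynkin element $\omega_n$, which lies in Solomon's descent algebra. Klyachko [Kl] proved that $\mathbb C\otimes\mathrm{Lie}(n)$ is induced from a faithful linear character of the group generated by an $n$-cycle. This is the model for the decompositions of group algebras of Coxeter groups given by descent algebras. In his study of Mantaci–Reutenauer algebras over arbitrary fields, Bonnafé [Bo, §10, Question 6] asked for a hyperoctahedral analogue. Douglass and Tomlin [DT] obtained one in characteristic zero.

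When $p$ divides $n$, Klyachko's description breaks down, already for the symmetric group. Erdmann and Schocker [ES] used the modular descent algebra to treat the case where $p^2\nmid n$. Bryant and Schocker [BS] reduced the study of Lie powers to degrees which are powers of $p$. Bryant, Danz, Erdmann and Müller [BDEM] made the same reduction for the vertices and sources of the Lie module, and settled the degrees $8$ and $9$ by computer. For a general power of $p$, the complexity of the module is known [CHN], but we know of no description of the module itself.

In this paper we give one, for all $n$ and all $K$. If $E$ is a vector space over a prime field $\mathbb F_q$, let $\mathrm{Aff}(E)=E\rtimes \mathrm{GL}(E)$. Let $\mathrm{St}(E)$ and $A(E)$ be the top integral homology groups of the lattices of linear and of affine subspaces of $E$. For $n=\prod_q q^{k_q}$, set
$$G_n=\prod_q \mathrm{Aff}(\mathbb F_q^{k_q})\qquad\text{and}\qquad M_n=\mathop{\boxtimes}_q\ \bigl(A(\mathbb F_q^{k_q})\otimes \mathrm{St}(\mathbb F_q^{k_q})\bigr).$$
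The group $G_n$ permutes the $n$ elements of $E_n=\prod_q\mathbb F_q^{k_q}$, so we view it as a subgroup of $\mathfrak S_n$. Our results are as follows.

**Theorem.** *Let $n\ge1$.*

(a) *$K\otimes \mathrm{Lie}(n)\simeq \mathrm{Ind}_{G_n}^{\mathfrak S_n}(K\otimes M_n)$. The same holds over the ring $\mathbb Z_p$ of $p$-adic integers, for every prime $p$.*

(b) *The $n$-th Lie power of a $K$-vector space $V$ is isomorphic, functorially in $V$, to the image of $\sum_{g\in G_n}g$ acting on $V^{\otimes n}\otimes M_n$.*

(c) *If $p>0$, then*
$$K\otimes\mathrm{Lie}(n)\simeq\bigoplus_{n=p^jm}\ \ \bigoplus_{\substack{\lambda\vdash m\\ \lambda\ p\text{-regular}}}(Y_j^\lambda)^{\oplus r_\lambda},$$
*where $r_\lambda$ is the rank of $\omega_m$ on the simple module $D^\lambda$. The modules $Y_j^\lambda$ are indecomposable and pairwise non-isomorphic. The module $Y^\lambda_j$ has vertex $\mathbb F_p^j$, acting freely on the $n$ letters, and its source is the endo-permutation module $K\otimes A(\mathbb F_p^j)$, of dimension $(p-1)(p^2-1)\cdots(p^j-1)$.*

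(d) *If $p>0$, there is a constant $c<1$ such that, for $n=p^k$ and $k\ge4$, the non-projective part of $K\otimes\mathrm{Lie}(n)$ has dimension at most $n^{k+1}c^n\,(n-1)!$.*

Statement (c) solves the problem, studied in [BDEM], of parametrizing the non-projective summands by vertices and sources. Bryant, Lim and Tan [BLT] proved that the Lie module is asymptotically projective when $n$ avoids the powers of $p$, and (d) removes this restriction. Our proof of (a) does not produce an explicit isomorphism. Also, when $p$ divides $m$, we obtain $r_\lambda$ as a rank and not by a character formula.

The paper is organized as follows. Section 1 fixes the notation. In Section 2, we study a class of modules which are determined by the characters of certain Brauer quotients. Section 3 deals with the modules $A(E)$ and $\mathrm{St}(E)$. In Section 4, we show that both sides of (a) belong to this class and have the same invariants. Section 5 contains (b) and an application to hyperoctahedral groups. Statements (c) and (d) are proved in Sections 6 and 7. We end with examples and questions.

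Several ingredients come from earlier work. Section 2 is a special case of the theory of endosplit $p$-permutation resolutions of Rickard [Ri]; see also Bouc [Bc] and Miller [Mi]. The fixed points of $p$-groups on the partition lattice, used in §4.A, were determined by Arone, Dwyer and Lesh [ADL] and by Arone and Brantner [AB]. Affine groups and Steinberg modules already appear in [ADL], in connection with Bredon homology. We include proofs of what we use from these papers. The module $A(E)$ goes back to Solomon [So] and Lusztig [Lu].

## 1. Notation, preliminaries

**1.A. General notation.** Modules over a group algebra $RG$ are finitely generated and free over $R$. If $H\subset G$, we denote by $\mathrm{Tr}_H^G$ the relative trace, and by $\mathrm{Tr}^G(U)$ the image of $\sum_{g\in G}g$ on a module $U$. For a subgroup $P$, we write $N(P)$ for its normalizer and set $\overline N(P)=N(P)/P$. The symmetric group of a finite set $\Omega$ is $\mathfrak S(\Omega)$. If $p>0$ and $\lambda$ is a $p$-regular partition of $m$, then $D^\lambda$ is the associated absolutely simple $K\mathfrak S_m$-module and $\mathcal P^\lambda$ is its projective cover.

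**1.B. Homology of lattices.** Let $L$ be a finite lattice. We denote by $C(L)$ the complex having in degree $r$ the basis of chains $\hat0=x_0<\dots<x_r=\hat1$. The differential is the alternating sum of the omissions of $x_1,\dots,x_{r-1}$. The homology is denoted by $H_*(L)$. If $|L|\ge2$, it is the reduced homology of $L\setminus\{\hat0,\hat1\}$, shifted by $2$.

If $L$ is geometric of rank $r$, then $H_*(L)$ is free and concentrated in degree $r$ (Folkman's theorem). If $g$ is an automorphism of $L$, the alternating sum of its traces on $H_*(L)$ is the Euler characteristic of $C(L^g)$.

**Theorem A (Björner–Walker [BW]).** *Let $x\in L$, and assume that the set $x^\perp$ of complements of $x$ is an antichain. Then*
$$H_*(L,K)\simeq\bigoplus_{y\in x^\perp}H_*([\hat0,y],K)\otimes H_*([y,\hat1],K),$$
*compatibly with the grading and with the automorphisms of $L$ fixing $x$. In particular, $C(L)$ is acyclic if $x$ has no complement.*

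The equivariance is seen as follows. We may assume that $x\neq\hat0,\hat1$. By [BW], the chains avoiding $x^\perp$ span an acyclic subcomplex, and the quotient by it is $\bigoplus_y C([\hat0,y])\otimes C([y,\hat1])$.

**1.C. The Lie module.** We identify $w\in\mathfrak S_n$ with the word $x_{w(1)}\cdots x_{w(n)}$. Then $\omega_n=[\dots[x_1,x_2],\dots,x_n]$, and $\mathrm{Lie}(n)=\mathbb Z\mathfrak S_n\,\omega_n$ is a direct summand of $\mathbb Z\mathfrak S_n$ as an abelian group. The Lie power $L^n(V)$ is $V^{\otimes n}\omega_n$, where $\mathfrak S_n$ acts on the right by permuting places. We write $\mathrm{Lie}(\Omega)$ when the letters are indexed by $\Omega$, and $\Pi(\Omega)$ for the lattice of partitions of $\Omega$.

**Theorem B.** *Let $|\Omega|=n$.*

(a) (Brandt; see [Re, Chapter 8].) *The Frobenius characteristic of $\mathrm{Lie}(n)$ is $\frac1n\sum_{d\mid n}\mu(d)\,\mathsf p_d^{\,n/d}$, where $\mathsf p_d$ is the power sum.*

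(b) (See [Wa], [Ro].) *$\mathrm{Lie}(\Omega)\simeq H_{n-1}(\Pi(\Omega))^*\otimes\mathrm{sgn}$ as $\mathbb Z\mathfrak S(\Omega)$-modules.*

(c) (Klyachko [Kl].) *The irreducible character indexed by $\lambda\vdash n$ occurs in $\mathbb C\otimes\mathrm{Lie}(n)$ whenever $\lambda\notin\{(n),(1^n),(2,2),(2,2,2)\}$.*

## 2. Pure modules

> **Hypothesis.** *In this section $G$ is a finite group, $p$ is a prime, $R$ is either $\mathbb Z_p$ or a field of characteristic $p$, and $K$ is the residue field of $R$.*

**2.A. Brauer quotients.** A *$p$-permutation module* is a direct summand of a permutation $RG$-module. If $U$ is such a module and $P$ is a $p$-subgroup, its Brauer quotient is
$$U(P)=K\otimes\Bigl(U^P\big/\textstyle\sum_{Q\subsetneq P}\mathrm{Tr}_Q^PU^Q\Bigr).$$
It is a $p$-permutation $K\overline N(P)$-module. We write $\mathrm{br}_P:U^P\to U(P)$ for the canonical map. The following facts are standard (see [Th, §§11 and 27]).

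1. We have $(RX)(P)=K[X^P]$ for a finite $G$-set $X$. The functor $U\mapsto U(P)$ commutes with duals and tensor products. Moreover $U(P)(Q/P)\simeq U(Q)$ if $P\trianglelefteq Q$.
2. If $u\in U^P$, then $\mathrm{br}_P(\mathrm{Tr}_P^Gu)=\mathrm{Tr}_1^{\overline N(P)}\mathrm{br}_P(u)$. Moreover $\mathrm{br}_Q(\mathrm{Tr}_P^Gu)=0$ unless $Q$ is conjugate to a subgroup of $P$.
3. If $U$ is indecomposable with vertex $P$, then $U(P)$ is non-zero and projective.
4. $(\mathrm{Ind}_H^GU)(P)=\bigoplus_{gH\in(G/H)^P}({}^gU)(P)$.

We shall also use the fact that a homomorphism which factors through a projective module is a trace from the trivial subgroup.

**Lemma 2.1.** *Let $C$ be a bounded complex of $p$-permutation modules. Assume that every $C(P)$ has homology only in degree $0$. Then $C$ is homotopy equivalent to $H_0(C)$, which is a $p$-permutation module.*

*Proof.* Suppose that the highest non-zero term is $C_r$, with $r>0$. Let $X$ be an indecomposable summand of $C_r$, with vertex $P$. The differential $d$ embeds $X(P)$ in $C_{r-1}(P)$. Since $X(P)$ is projective, hence injective, this embedding has a retraction, and the retraction is a trace.

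By facts 1 and 2, it lifts to a $G$-homomorphism $\rho:C_{r-1}\to X$. The endomorphism $\rho d|_X$ induces the identity of $X(P)\ne0$. As $\mathrm{End}_{RG}(X)$ is local, $\rho d|_X$ is invertible. So $X\to dX$ is a contractible direct summand of $C$, which we can remove. Repeating this, and arguing dually in negative degrees, we are left with a complex concentrated in degree $0$. ∎

**2.B. Purity.** A bounded complex $C$ of $p$-permutation modules is called *pure* if, for every $p$-subgroup $P$, the homology of $C(P)$ vanishes outside the degree $-\log_p|P|$. Taking $P=1$, we see that $M=H_0(C)$ is free over $R$, and that $C$ is homotopy equivalent to $M$ as a complex of $R$-modules. We then say that the module $M$ is *pure*, and we set
$$M[P]=H_{-\log_p|P|}(C(P)).$$
By fact 1, $M[P]$ is a pure $K\overline N(P)$-module, and $M[P][Q/P]=M[Q]$ if $P\trianglelefteq Q$.

**Proposition 2.2.** *Let $M$ and $M'$ be pure modules.*

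(a) *$\mathrm{Hom}_R(M,M')$ is a $p$-permutation module. Its Brauer quotient at $P$ is $\mathrm{Hom}_K(M[P],M'[P])$, compatibly with composition.*

(b) *Up to isomorphism, $M[P]$ depends only on $M$. Direct summands of $M$ are pure.*

(c) *If $M[P]=0$ for all $P\ne1$, then $M$ is projective.*

*Proof.* Let $C$ and $C'$ be pure complexes for $M$ and $M'$. The Brauer quotient of $\mathrm{Hom}^\bullet_R(C,C')$ at $P$ is $\mathrm{Hom}^\bullet_K(C(P),C'(P))$. Its homology is $\mathrm{Hom}_K(M[P],M'[P])$, in degree $0$. By Lemma 2.1, $\mathrm{Hom}_R^\bullet(C,C')$ is homotopy equivalent to the $p$-permutation module $\mathrm{Hom}_R(M,M')$.

Homotopy equivalences are preserved by taking fixed points and Brauer quotients. So, for any subgroup $H$, the $H$-homomorphisms $M\to M'$ are the homotopy classes of $H$-equivariant chain maps $C\to C'$. Moreover, $\mathrm{br}_P$ sends the class of $f$ to the map induced by $f(P)$ on homology. This proves (a) and the first assertion of (b).

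The finite $R$-algebra of $G$-equivariant chain endomorphisms of $C$ maps onto $\mathrm{End}_{RG}(M)$, so idempotents lift to it. This completes the proof of (b).

In (c), the module $\mathrm{End}_R(M)$ is projective by (a) and fact 3. So $\mathrm{Id}_M$ is a trace from the trivial subgroup, and $M$ is projective. ∎

**Proposition 2.3.** *Let $M$ be an indecomposable pure module with vertex $P$.*

(a) *$M[Q]=0$ unless $Q$ is conjugate to a subgroup of $P$.*

(b) *$M[Q]$ has no non-zero projective summand unless $Q$ is conjugate to $P$.*

(c) *$M[P]$ is an indecomposable projective $K\overline N(P)$-module, and the pair $(P,M[P])$ determines $M$ among indecomposable pure modules.*

*Proof.* By Higman's criterion, $\mathrm{Id}_M$ is a trace from $P$. So (a) follows from fact 2 and Proposition 2.2 (a).

Suppose that $M[Q]$ has a non-zero projective summand. The projection onto it is a trace, so it equals $\mathrm{br}_Q(f)$ for some $f\in\mathrm{Tr}_Q^G\mathrm{End}_{RQ}(M)$. Since $\mathrm{br}_Q(f)$ is not nilpotent, $f$ is invertible. Hence $M$ is relatively $Q$-projective. Together with (a), this proves (b).

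Choose $Q$ maximal such that $M[Q]\ne0$. By Proposition 2.2 (c), applied to $\overline N(Q)$, the module $M[Q]$ is projective. So $Q$ is conjugate to $P$ by (b), and $M[P]$ is non-zero and projective. All its endomorphisms are traces, so they lift to $M$. Thus its endomorphism ring is local.

Finally, let $M'$ be indecomposable and pure with the same pair. An isomorphism $M[P]\to M'[P]$ and its inverse lift in the same way to $f:M\to M'$ and $f':M'\to M$. Then $f'f$ is invertible, so $M\simeq M'$. ∎

Consequently, for any pure module $M$:

**(2.4)** *The indecomposable summands of $M$ with vertex $P$ correspond bijectively, with multiplicities, to the indecomposable projective summands of $M[P]$.*

**Corollary 2.5.** *Let $M$ and $M'$ be pure. If $M[P]$ and $M'[P]$ have the same Brauer character for every $p$-subgroup $P$, then $M\simeq M'$.*

*Proof.* After cancelling, we may assume that $M$ and $M'$ have no common indecomposable summand. Suppose that they are not both zero. Let $P$ be of maximal order among the vertices of their indecomposable summands. By Proposition 2.3, $M[P]$ and $M'[P]$ are projective and not both zero. They have the same Brauer character, so they are isomorphic. By (2.4) and Proposition 2.3 (c), $M$ and $M'$ have a common summand, a contradiction. ∎

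## 3. Steinberg modules

**3.A. Definitions.** Let $q$ be a prime and let $E$ be an $\mathbb F_q$-vector space of dimension $k$. Let $\mathcal S(E)$ be the lattice of its linear subspaces, and $\mathcal A(E)$ the lattice of its affine subspaces, including $\varnothing$. These lattices are geometric. We set
$$\mathrm{St}(E)=H_k(\mathcal S(E)),\qquad A(E)=H_{k+1}(\mathcal A(E)),\qquad M(E)=A(E)\otimes \mathrm{St}(E).$$
These are $\mathbb Z\,\mathrm{Aff}(E)$-modules, and the translations act trivially on $\mathrm{St}(E)$.

We recall the classical properties of the Steinberg module. It has rank $q^{k(k-1)/2}$, and its character vanishes on the elements of $\mathrm{GL}(E)$ of order divisible by $q$. It is projective over $\mathbb Z_q\mathrm{GL}(E)$. Its reduction modulo $q$ is absolutely simple and self-dual.

If $k\geq 1$, the complements of a point in $\mathcal A(E)$ are the $q^k-1$ affine hyperplanes which avoid it. So, by Theorem A and induction, $A(E)$ has rank $a_k=\prod_{i=1}^k(q^i-1)$. In particular, $M(E)$ has rank $|\mathrm{GL}(E)|$. If $P\subset E$ is a group of translations, then

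**(3.1)** $\qquad\mathcal A(E)^P=\mathcal A(E/P).$

**Lemma 3.2.** *If $\Gamma\subset\mathrm{Aff}(E)$ has a non-trivial normal subgroup $Q$ of order prime to $q$, then $C(\mathcal A(E)^\Gamma)$ is acyclic.*

*Proof.* Every non-empty $Q$-stable affine subspace contains a $Q$-fixed point, namely the barycentre of an orbit. So $E^Q$ is an element of $\mathcal A(E)^\Gamma$, different from $E$, which meets every non-empty element of this lattice. It has no complement, and Theorem A applies. ∎

**3.B. Properties.**

**Proposition 3.3.** *Assume that $k\ge1$, and let $p$ be a prime.*

(a) *The character of $M(E)$ is $\mathrm{Ind}_E^{\mathrm{Aff}(E)}\chi$, for any non-trivial linear character $\chi$ of $E$.*

(b) *If $p\ne q$, then $\mathbb Z_p\otimes M(E)$ is projective.*

(c) *If $K$ has characteristic $q$, then the restriction of $K\otimes A(E)$ to $E$ is an indecomposable endo-permutation module with vertex $E$.*

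*Proof.* (a) Let $g\in\mathrm{Aff}(E)$. If $g$ is not a $q$-element, its trace on $A(E)$ is zero, by Lemma 3.2 applied to $\langle g\rangle$. If $g$ is a $q$-element outside $E$, its trace on $\mathrm{St}(E)$ is zero. If $g$ is a non-zero translation, its trace on $A(E)$ is $-a_{k-1}$ by (3.1), so its trace on $M(E)$ is $-|\mathrm{GL}(E)|/(q^k-1)$. These are the values of $\mathrm{Ind}_E^{\mathrm{Aff}(E)}\chi$, because $\mathrm{GL}(E)$ permutes the non-trivial characters of $E$ transitively. The degrees also agree.

(b) Shift $\mathbb Z_p\otimes C(\mathcal A(E))$ so that its homology is in degree $0$. By Lemma 3.2, its Brauer quotients at non-trivial $p$-subgroups are acyclic. So $\mathbb Z_p\otimes A(E)$ is projective by Proposition 2.2 (c), and so is its tensor product with $\mathrm{St}(E)$.

(c) By (3.1), $K\otimes A(E)$ is a pure $KE$-module, with $(K\otimes A(E))[P]=K\otimes A(E/P)$. So it is an endo-permutation module, by Proposition 2.2 (a).

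The sum of the traces of the elements of $E$ on $A(E)$ is $a_k-(q^k-1)a_{k-1}=0$. Hence $\sum_{e\in E}e$ annihilates $A(E)$. In the same way, $K\otimes A(E/P)$ has no free $K[E/P]$-summand if $P\ne E$. For $P=E$ it is one-dimensional. We conclude by (2.4). ∎

Set $I_n=\mathrm{Ind}_{G_n}^{\mathfrak S_n}M_n$.

**Corollary 3.4.** *The modules $I_n$ and $\mathrm{Lie}(n)$ have the same character. If the prime $p$ does not divide $n$, then $\mathbb Z_p\otimes I_n$ is projective.*

*Proof.* By Proposition 3.3 (a), the character of $I_n$ is $\mathrm{Ind}_{E_n}^{\mathfrak S_n}\chi$, where $\chi$ is non-trivial on each Sylow subgroup of $E_n$. An element of order $d$ of $E_n$ has cycle type $(d^{n/d})$. For $d\mid n$, the sum of the values of $\chi$ on the elements of order $d$ is multiplicative in $d$. It equals $-1$ if $d$ is prime, and $0$ if $d$ is a higher power of a prime. So it is $\mu(d)$, and the first assertion follows from Theorem B (a). The second follows from Proposition 3.3 (b). ∎

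## 4. The Lie module as an induced module

> **Hypothesis.** *In this section $p$, $R$ and $K$ are as in Section 2.*

Let $P$ be an elementary abelian $p$-group acting freely on a finite set $\Omega$. We can write $\Omega=P\times\Omega'$, and then $\mathrm{Aff}(P)\times\mathfrak S(\Omega')$ is a subgroup of the normalizer $N(P)$ of $P$ in $\mathfrak S(\Omega)$. For a $K\mathfrak S(\Omega')$-module $Z$, we set
$$\Phi_P(Z)=\mathrm{Ind}_{\mathrm{Aff}(P)\times\mathfrak S(\Omega')}^{N(P)}\bigl(\mathrm{St}(P)\boxtimes Z\bigr).$$
This is a $K\overline N(P)$-module. Its Brauer character depends only on that of $Z$.

**4.A. The partition lattice.**

**Proposition 4.1.** *The module $R\otimes\mathrm{Lie}(\Omega)$ is pure. For a $p$-subgroup $P$ of $\mathfrak S(\Omega)$, we have $(R\otimes\mathrm{Lie}(\Omega))[P]=0$ unless $P$ is elementary abelian and acts freely. In that case,*
$$(R\otimes\mathrm{Lie}(\Omega))[P]\simeq\Phi_P(K\otimes\mathrm{Lie}(\Omega')).$$

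*Proof.* We first compute the homology of the lattice $\Pi(\Omega)^P$.

Assume that $P$ is transitive, with point stabilizer $P_0$. Then $\Pi(\Omega)^P$ is the interval $[P_0,P]$ in the lattice of subgroups. Let $F$ be the Frattini subgroup of $P$. If $F\not\subset P_0$, then $P_0F$ has no complement in this interval, so the homology is zero. If $F\subset P_0$, then $P_0$ is normal, hence trivial. In that case $P$ is elementary abelian and $\Pi(\Omega)^P=\mathcal S(P)$.

In general, let $x$ be the partition into $P$-orbits. An invariant partition $y$ is a complement of $x$ if and only if $P$ permutes its blocks transitively and each block meets each orbit in exactly one point. These complements form an antichain. The stabilizer of a block of $y$ fixes this block pointwise. Hence, in $\Pi(\Omega)^P$, we have
$$[\hat0,y]\simeq\Pi(\Omega/P)\qquad\text{and}\qquad[y,\hat1]\simeq\Pi(y)^P,$$
where $P$ acts faithfully and transitively on the set $y$ of blocks. By Theorem A and the transitive case, $H_*(\Pi(\Omega)^P,K)=0$ unless $P$ is elementary abelian and acts freely on $\Omega$.

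Assume that this holds, and let $|P|=p^j$ and $|\Omega'|=m$. The group $N(P)$ permutes the complements of $x$ transitively. The stabilizer of the complement $\{\{a\}\times\Omega'\}_{a\in P}$ is $\mathrm{Aff}(P)\times\mathfrak S(\Omega')$. By Theorem A, $H_*(\Pi(\Omega)^P,K)$ is concentrated in degree $j+m-1$, where it is $\Phi_P\bigl(H_{m-1}(\Pi(\Omega'),K)\bigr)$.

Now let $\mathcal B(\Omega)$ be the lattice of subsets of $\Omega$. Its homology is the sign module, in degree $|\Omega|$, and $\mathcal B(\Omega)^P=\mathcal B(\Omega/P)$. Consider the complex of permutation modules
$$R\otimes C(\Pi(\Omega))^*\otimes C(\mathcal B(\Omega)),$$
with all degrees lowered by $1$. By Theorem B (b), its homology is $R\otimes\mathrm{Lie}(\Omega)$, in degree $0$.

Its Brauer quotient at $P$ is acyclic unless $P$ is elementary abelian and acts freely. In that case the homology lies in degree $-(j+m-1)+m-1=-j$. Since $K\otimes \mathrm{St}(P)$ is self-dual, this homology is
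$$\Phi_P\bigl(H_{m-1}(\Pi(\Omega'),K)^*\otimes\mathrm{sgn}\bigr)=\Phi_P(K\otimes\mathrm{Lie}(\Omega')).\qquad∎$$

**4.B. Modules induced from affine groups.** Let $E$ be an $\mathbb F_p$-vector space, let $\Omega=E\times\Lambda$, and let $X$ be a projective $R\mathfrak S(\Lambda)$-module. We set
$$U(E,X)=\mathrm{Ind}_{\mathrm{Aff}(E)\times\mathfrak S(\Lambda)}^{\mathfrak S(\Omega)}\bigl(M(E)\boxtimes X\bigr).$$

**Proposition 4.2.** *The module $U(E,X)$ is pure, and $U(E,X)[P]=0$ unless $P$ is conjugate to a subgroup of $E$. If $E=P\oplus E'$ and $\Omega'=E'\times\Lambda$, then*
$$U(E,X)[P]\simeq\Phi_P\bigl(K\otimes U(E',X)\bigr).$$

*Proof.* Let $H=\mathrm{Aff}(E)\times\mathfrak S(\Lambda)$. The module $\mathrm{St}(E)\boxtimes X$ is inflated from a projective $R[H/E]$-module. So it is a $p$-permutation module. Its Brauer quotient at $P$ is its reduction to $K$ if $P\subset E$, and is zero otherwise.

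Tensor this module with $C(\mathcal A(E))$, and lower the degrees by $\dim E+1$. By (3.1), we obtain a pure complex for $H$, with homology $M(E)\boxtimes X$. Its Brauer quotient at $P\subset E$ has homology
$$K\otimes\bigl(A(E/P)\otimes \mathrm{St}(E)\bigr)\boxtimes X.$$
By fact 4, the complex induced to $\mathfrak S(\Omega)$ is pure, and the vanishing statement holds.

Let $P\subset E$. Subgroups of $E$ of the same order are conjugate in $H$. So the cosets $gH$ such that $g^{-1}Pg\subset E$ form a single $N(P)$-orbit. Therefore
$$U(E,X)[P]\simeq\mathrm{Ind}_{N_H(P)}^{N(P)}\Bigl(K\otimes\bigl(A(E/P)\otimes \mathrm{St}(E)\bigr)\boxtimes X\Bigr).$$

Now apply Theorem A to the element $P$ of $\mathcal S(E)$. Its complements are the supplementary subspaces, and the stabilizer of $P$ permutes them transitively. So the restriction of $K\otimes \mathrm{St}(E)$ to $N_{\mathrm{Aff}(E)}(P)$ is induced from the module $K\otimes\mathrm{St}(P)\boxtimes \mathrm{St}(E')$ of $\mathrm{Aff}(P)\times\mathrm{Aff}(E')$. On this subgroup, $A(E/P)$ is $A(E')$, with $\mathrm{Aff}(P)$ acting trivially. Hence
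$$U(E,X)[P]\simeq\mathrm{Ind}_{\mathrm{Aff}(P)\times\mathrm{Aff}(E')\times\mathfrak S(\Lambda)}^{N(P)}\bigl(K\otimes \mathrm{St}(P)\boxtimes M(E')\boxtimes X\bigr).$$
The result follows by inducing first to $\mathrm{Aff}(P)\times\mathfrak S(\Omega')$. ∎

**4.C. Comparison.** We can now prove statement (a).

**Theorem 4.3.** *For every prime $p$, we have $\mathbb Z_p\otimes\mathrm{Lie}(n)\simeq\mathbb Z_p\otimes I_n$. Consequently, $\mathrm{Lie}(n)$ and $I_n$ become isomorphic over every field.*

*Proof.* Write $n=p^km$ with $p\nmid m$, and let $E=\mathbb F_p^k$. By Corollary 3.4, $X=\mathbb Z_p\otimes I_m$ is projective. By transitivity of induction,
$$U(\mathbb F_p^{\,i},X)\simeq\mathbb Z_p\otimes I_{p^im}\qquad\text{for all } i\ge0.$$
So both modules are pure, by Propositions 4.1 and 4.2.

The elementary abelian $p$-subgroups of $\mathfrak S_n$ which act freely are exactly the conjugates of the subgroups of $E$. If $P$ is any other $p$-subgroup, the functor $[P]$ vanishes on both modules. If $P\subset E$, it gives respectively
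$$\Phi_P\bigl(\mathbb F_p\otimes\mathrm{Lie}(n/|P|)\bigr)\qquad\text{and}\qquad\Phi_P\bigl(\mathbb F_p\otimes I_{n/|P|}\bigr).$$
By Corollary 3.4, these two modules have the same Brauer character. The isomorphism over $\mathbb Z_p$ now follows from Corollary 2.5.

It gives an isomorphism over every field of characteristic $p$. In characteristic zero, Corollary 3.4 suffices. ∎

## 5. Lie powers, higher Lie modules

In this section $K$ is any field.

**5.A. Lie powers.** Let $V$ be a $K$-vector space. We let $\mathfrak S_n$ act on the left on $V^{\otimes n}$ by $gu=ug^{-1}$.

**Theorem 5.1.** *There is an isomorphism $L^n(V)\simeq\mathrm{Tr}^{G_n}(V^{\otimes n}\otimes M_n)$, functorial in $V$.*

*Proof.* Taking the coefficient of $1\in\mathfrak S_n$ identifies $(V^{\otimes n}\otimes K\mathfrak S_n)^{\mathfrak S_n}$ with $V^{\otimes n}$. It sends the trace of $u\otimes a$ to $ua$. Therefore
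$$\mathrm{Tr}^{\mathfrak S_n}\bigl(V^{\otimes n}\otimes\mathrm{Lie}(n)\bigr)\simeq V^{\otimes n}\omega_n=L^n(V).$$
On the other hand, for any $KG_n$-module $Z$, the projection onto $1\otimes Z$ identifies $\mathrm{Tr}^{\mathfrak S_n}(\mathrm{Ind}_{G_n}^{\mathfrak S_n}Z)$ with $\mathrm{Tr}^{G_n}(Z)$. Take $Z=V^{\otimes n}\otimes M_n$ and apply Theorem 4.3. ∎

Being functorial, this isomorphism respects the action of any group on $V$. Assume that $K$ has characteristic $p>0$, and let $E=\mathbb F_p^k$. Since $K\otimes\mathrm{St}(E)$ is projective for $\mathrm{GL}(E)$, the formula becomes

**(5.2)** $\qquad L^{p^k}(V)\simeq\Bigl(\mathrm{St}(E)\otimes\mathrm{Tr}^E\bigl(V^{\otimes p^k}\otimes A(E)\bigr)\Bigr)^{\mathrm{GL}(E)}.$

This describes the Lie powers to which the reduction of [BS] leads.

**5.B. Hyperoctahedral groups.** Let $W_n$ be the group of signed permutations. Let $\lambda=(\lambda^+,\lambda^-)$ be a bipartition of $n$, and let $m_i^\varepsilon$ be the number of parts of $\lambda^\varepsilon$ equal to $i$. We extend $M_i$ to a module $M_i^\varepsilon$ for the subgroup $\{\pm1\}\times G_i$ of $W_i$, on which $-1$ acts by the sign $\varepsilon$. We set
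$$H_\lambda=\prod_{i,\varepsilon}(\{\pm1\}\times G_i)\wr\mathfrak S_{m_i^\varepsilon}\qquad\text{and}\qquad M_\lambda=\mathop{\boxtimes}_{i,\varepsilon}(M_i^\varepsilon)^{\otimes m_i^\varepsilon}.$$
The next result is a modular counterpart of the decomposition asked for in [Bo, Question 6].

**Corollary 5.3.** *If $p\ne2$, the module $KW_n$ has a filtration whose associated graded module is $\bigoplus_\lambda\mathrm{Ind}_{H_\lambda}^{W_n}(K\otimes M_\lambda)$. The dimension of the term indexed by $\lambda$ is the size of the conjugacy class of type $\lambda$.*

*Proof.* Identify $KW_n$ with the span of the words in $x_{\pm1},\dots,x_{\pm n}$ in which each index $1,\dots,n$ occurs exactly once, with some sign. Use the Poincaré–Birkhoff–Witt filtration. The graded module is the sum, over the partitions of $\{1,\dots,n\}$, of the tensor products of the spaces of Lie elements attached to the blocks.

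For a block of size $i$, this space is $\mathrm{Ind}_{\mathfrak S_i}^{W_i}(K\otimes\mathrm{Lie}(i))$. By Theorem 4.3, and since $p\neq2$, it is the sum of the modules induced from $K\otimes M_i^+$ and $K\otimes M_i^-$. Collecting the terms gives the first assertion. Since $M_i$ has rank $|G_i|/i$, the term indexed by $\lambda$ has dimension $|W_n|/\prod_{i,\varepsilon}(2i)^{m_i^\varepsilon}m_i^\varepsilon!$, as claimed. ∎

Omitting the signs gives the corresponding statement for $K\mathfrak S_n$, in every characteristic.

## 6. Indecomposable summands

> **Hypothesis.** *From now on, $K$ has characteristic $p>0$, and we write $\mathrm{Lie}_K(n)=K\otimes\mathrm{Lie}(n)$.*

**6.A. Projective summands.** Let $\lambda$ be a $p$-regular partition of $m$. Recall that $r_\lambda$ is the rank of $\omega_m$ on $D^\lambda$.

**Lemma 6.1.** *The multiplicity of $\mathcal P^\lambda$ as a direct summand of $\mathrm{Lie}_K(m)$ is $r_\lambda$. Moreover, $r_\lambda=\dim\mathrm{Tr}^{G_m}(M_m^*\otimes D^\lambda)$.*

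*Proof.* The module $\mathrm{Lie}_K(m)$ is the image of the endomorphism $f:a\mapsto a\omega_m$ of $K\mathfrak S_m$. Like any map between projective modules, $f$ is the direct sum of an isomorphism and of a map with image in the radical. The image of the second map has no non-zero projective summand, since projective modules are injective. The multiplicity of $\mathcal P^\lambda$ in the first part is the rank of $\mathrm{Hom}(f,D^\lambda)$, which is $r_\lambda$.

The multiplicity of $\mathcal P^\lambda$ in a module $Z$ is also the dimension of the space $\mathrm{Tr}^{\mathfrak S_m}(Z^*\otimes D^\lambda)$ of maps $Z\to D^\lambda$ which factor through a projective module. The second formula follows from Theorem 4.3, as in the proof of Theorem 5.1. ∎

**6.B. The modules $Y_j^\lambda$.** Let $n=p^jm$, where $m$ may now be divisible by $p$. Let $E=\mathbb F_p^j$ act freely on $E\times\{1,\dots,m\}$. Then
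$$\overline N(E)=B\rtimes(\mathrm{GL}(E)\times\mathfrak S_m),$$
where $B$ is the quotient of $E^m$ by the diagonal subgroup. The module $\Phi_E(Z)$ is induced from the second factor. So its module of $B$-coinvariants is $\mathrm{St}(E)\boxtimes Z$.

**Lemma 6.2.** *The modules $\Phi_E(\mathcal P^\lambda)$ are projective, indecomposable and pairwise non-isomorphic. If $Z$ has no non-zero projective summand, then neither has $\Phi_E(Z)$.*

*Proof.* Since $B$ is a $p$-group, a non-zero module has non-zero $B$-coinvariants. Taking coinvariants also sends projective modules to projective modules. The modules $\mathrm{St}(E)\boxtimes\mathcal P^\lambda$ are projective, indecomposable and pairwise non-isomorphic, so the first assertion follows.

A non-zero projective summand of $\Phi_E(Z)$ gives one of $\mathrm{St}(E)\boxtimes Z$. Restricting to $\mathfrak S_m$, we get one of $Z$. ∎

By Proposition 4.2, $U(E,\mathcal P^\lambda)[E]\simeq\Phi_E(\mathcal P^\lambda)$. By (2.4) and Lemma 6.2, the module
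$$U(E,\mathcal P^\lambda)=\mathrm{Ind}_{\mathrm{Aff}(E)\times\mathfrak S_m}^{\mathfrak S_n}\bigl(M(E)\boxtimes\mathcal P^\lambda\bigr)$$
has exactly one indecomposable summand with vertex $E$. We denote it by $Y_j^\lambda$. In particular, $Y_0^\lambda=\mathcal P^\lambda$.

**Theorem 6.3.** *The modules $Y_j^\lambda$ are pairwise non-isomorphic, and $K\otimes A(\mathbb F_p^j)$ is a source of $Y_j^\lambda$. We have*
$$\mathrm{Lie}_K(n)\simeq\bigoplus_{n=p^jm}\ \bigoplus_{\lambda}\,(Y_j^\lambda)^{\oplus r_\lambda},$$
*where $\lambda$ runs over the $p$-regular partitions of $m$.*

*Proof.* The first assertion follows from Lemma 6.2 and Proposition 2.2 (b).

The module $M(E)\boxtimes\mathcal P^\lambda$ is relatively $E$-projective, and its restriction to $E$ is a sum of copies of $K\otimes A(E)$. So $Y_j^\lambda$ is a summand of $\mathrm{Ind}_E^{\mathfrak S_n}(K\otimes A(E))$. By Proposition 3.3 (c), $K\otimes A(E)$ is a source.

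By Proposition 4.1 and (2.4), every vertex of a summand of $\mathrm{Lie}_K(n)$ is conjugate to one of the groups $E=\mathbb F_p^j$. Moreover, the summands with vertex $E$ correspond to the indecomposable projective summands of $\Phi_E(\mathrm{Lie}_K(m))$. By Lemmas 6.1 and 6.2, these are the $\Phi_E(\mathcal P^\lambda)$, with multiplicities $r_\lambda$. By Proposition 2.3 (c), the summand corresponding to $\Phi_E(\mathcal P^\lambda)$ is $Y_j^\lambda$. ∎

**Remark 6.4.** Let $p^k$ be the $p$-part of $n$. Since $\mathrm{Lie}_K(n/p^k)$ is non-zero and projective, some $Y_k^\lambda$ occurs in $\mathrm{Lie}_K(n)$. Its source has dimension greater than $1$ if $p^k>2$. In that case $\mathrm{Lie}_K(n)$ is not induced from a one-dimensional module of any subgroup. So Klyachko's theorem cannot be extended in its original form.

We write $Z^{\mathrm{pf}}$ for the sum of the non-projective terms in a decomposition of $Z$ into indecomposable modules.

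**Corollary 6.5.** *Let $k\ge1$. The module $\mathrm{Lie}_K(p^k)^{\mathrm{pf}}$ is indecomposable if and only if $k=1$ or $p^k\in\{4,8,9\}$.*

*Proof.* By Theorem 6.3, it is indecomposable if and only if none of the modules $\mathrm{Lie}_K(p^i)$, for $1\le i<k$, has a non-zero projective summand.

For $m=p^i\in\{2,3,4\}$ there is no such summand, since $(m-1)!$ is smaller than the order of a Sylow $p$-subgroup of $\mathfrak S_m$.

It remains to find one for $m=8$, for $m=9$ and for $m=p\ge5$. The partitions $(3,2,1)$, $(4,2)$ and $(p-2,2)$ are $p$-cores for $p=2$, $p=3$ and $p\geq5$ respectively. So in these cases $\mathfrak S_m$ has a non-principal block, and by Theorem B (c) the Lie module has a non-zero component in it. The defect groups of this block fix a letter, whereas the vertices in Theorem 6.3 act freely. So this component is projective (a fact due to Erdmann and Tan [ET]). ∎

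## 7. The size of the non-projective part

Let $b$ be the principal block idempotent of $K\mathfrak S_{p^3}$, and let $\theta=\dim(bK\mathfrak S_{p^3})/(p^3)!$. The cores listed in the last proof show that $b\ne1$, so $0<\theta<1$. We set
$$c=\bigl(\theta^p+(1-\theta)^p\bigr)^{1/p^4}<1.$$

**Theorem 7.1.** *If $n=p^k$ with $k\ge4$, then $\dim\mathrm{Lie}_K(n)^{\mathrm{pf}}\le n^{k+1}c^n\,(n-1)!$.*

*Proof.* Let $E=\mathbb F_p^k$ and $A=K\otimes A(E)$. Choose a subgroup $F\subset E$ of order $p^3$, and let $T=E/F$. Inside $\mathfrak S(E)$, set
$$B=\prod_{t\in T}\mathfrak S(t),\qquad\Gamma=BE,\qquad Z=\mathrm{Ind}_E^\Gamma A.$$
We have $B\cap E=F$, so the restriction of $Z$ to $B$ is $\mathrm{Ind}_F^BA$.

For $J\subset T$, let $b_J\in KB$ be the product of the idempotents $b$ in the factors $t\in J$ and $1-b$ in the other factors. Then $Z=\bigoplus_Jb_JZ$. Since $b_JKB$ is free as a right $KF$-module,
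$$\dim b_JZ=\theta^{|J|}(1-\theta)^{|T|-|J|}\dim Z.\tag{1}$$

Suppose that no non-zero translation of $T$ stabilizes $J$. Then $J\ne T$. A vertex of an indecomposable summand of the $KB$-module $b_JZ$ is conjugate to a subgroup of $F$, so it acts freely. It also lies in a defect group which fixes a point of each coset $t\notin J$. So it is trivial, and $b_JZ$ is projective. Hence the $K\Gamma$-module
$$\bigoplus_{t\in T}b_{J+t}Z\simeq\mathrm{Ind}_B^\Gamma(b_JZ)$$
is a projective summand of $Z$.

A non-zero translation of $T$ has $n/p^4$ orbits, each of size $p$. By (1), the subsets $J$ which it stabilizes contribute $c^n\dim Z$ to the dimension of $Z$. Therefore
$$\dim Z^{\mathrm{pf}}\le nc^n\dim Z.\tag{2}$$

Finally, $K\otimes M(E)$ is relatively $E$-projective. So, by Theorem 4.3, $\mathrm{Lie}_K(n)$ is a summand of the direct sum of $p^{k(k-1)/2}$ copies of $\mathrm{Ind}_\Gamma^{\mathfrak S_n}Z$. This sum has dimension $|\mathrm{GL}(E)|\,(n-1)!\le n^k(n-1)!$. The result now follows from (2). ∎

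## 8. Examples

**Example 8.1.** If $n$ is squarefree, then $G_n$ is the normalizer of the group generated by an $n$-cycle. It acts on $M_n\simeq\mathbb Z[\zeta_n]$ by multiplications by roots of unity and by Galois automorphisms, up to twisting by a unit. Over $\mathbb C$, Theorem 4.3 is then exactly Klyachko's theorem.

**Example 8.2.** The table gives the data for the first prime powers. For $n=8$ and $n=9$, Corollary 6.5 and the dimensions $21$ and $16$ of the sources agree with the computer calculations of [BDEM].

| $p$ | $n$ | $[\mathfrak S_n:G_n]$ | rank of $A$ | rank of $\mathrm{St}$ | rank of $\mathrm{Lie}(n)$ |
|---|---|---|---|---|---|
| $p$ | $p$ | $(p-2)!$ | $p-1$ | $1$ | $(p-1)!$ |
| $2$ | $4$ | $1$ | $3$ | $2$ | $6$ |
| $2$ | $8$ | $30$ | $21$ | $8$ | $5040$ |
| $3$ | $9$ | $840$ | $16$ | $3$ | $40320$ |

## 9. Questions

(1) By Theorem 4.3, $\mathrm{Lie}(n)$ and $I_n$ lie in the same genus. Are they isomorphic over $\mathbb Z$? Is there an explicit isomorphism over $\mathbb Z_p$, playing the role of Klyachko's idempotent?

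(2) Can $r_\lambda$ be expressed in terms of decomposition numbers when $p$ divides $|\lambda|$? This amounts to determining the maximal projective submodule of $\mathrm{Lie}_K(n)$, a problem raised by Selick and Wu [SW]. By Theorem 6.3, it is the only information still needed to obtain all the multiplicities.

(3) For which finite Coxeter groups, and which primes, does the top homology of the intersection lattice have a similar description?
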